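# The Cost of the Up-Rules in Classical Logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The three up-rules of the local system SKS for classical propositional logic are cut, co-weakening and co-contraction. All three are admissible. We determine, for each set of them, whether it can be eliminated at polynomial cost. Cut and co-weakening can be eliminated together in polynomial time, where the best known bound was quasipolynomial. Eliminating co-contraction as well is exponentially expensive: there are tautologies of size $O(n)$ with polynomial-size proofs in SKS whose proofs in the remaining system KS all have size $2^{\Omega(n^{1/3})}$. Both results confirm conjectures on the proof complexity of deep inference.

**Contents.** 1. Introduction. 2. The Calculus of Structures. 3. Eliminating the Cut. 4. Eliminating Co-Contraction. 5. Conclusions.

## 1 Introduction

Dropping an admissible rule loses no theorems, but it may lose short proofs. Brünnler [4], building on work with Tiu [5], presents a system SKS for classical logic whose rules are all local. He shows that its three up-rules are admissible:

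$$
\mathsf{ai}{\uparrow}\ \frac{S\{a\wedge\bar a\}}{S\{\mathsf f\}}\qquad\quad
\mathsf{aw}{\uparrow}\ \frac{S\{a\}}{S\{\mathsf t\}}\qquad\quad
\mathsf{ac}{\uparrow}\ \frac{S\{a\}}{S\{a\wedge a\}}\quad.
$$

They are called *cut*, *co-weakening* and *co-contraction*, and the system without them is called KS. His argument passes through cut elimination in the sequent calculus, which can enlarge a proof exponentially. We ask how much of this growth is necessary.

Bruscoli and Guglielmi [6] showed that SKS is polynomially equivalent to Frege systems. Jeřábek [18] showed that, if co-contraction is kept, a proof of size $s$ can be made cut-free in size $s^{O(\log s)}$. He used the simulation of the sequent calculus by its monotone fragment due to Atserias, Galesi and Pudlák [2]. A direct procedure with the same bound is in [7]. The simulation in [2] was later made polynomial by Jeřábek [19] and by Buss, Kabanets, Kolokolova and Koucký [8]. However, it then produces dag-like proofs, while derivations in the calculus of structures correspond to tree-like ones. The conjecture that a polynomial bound holds in the calculus of structures is recorded in [11].

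For KS itself the opposite was conjectured: that it does not polynomially simulate $\mathsf{KS}\cup\{\mathsf{ac}{\uparrow}\}$, see [6, 7, 11, 22]. Das [10, 11] showed that KS is quite strong. It polynomially simulates truth tables, has quasipolynomial proofs of the pigeonhole principle, and is not polynomially simulated by bounded-depth Frege systems. To our knowledge, no superpolynomial lower bound for KS was known.

We prove both conjectures. Let $\mathcal S$ be any system with $\mathsf{KS}\subseteq\mathcal S\subseteq\mathsf{SKS}$.

1. If $\mathcal S$ contains co-contraction or cut, then it polynomially simulates SKS (Theorem 3.10).
2. If $\mathcal S$ contains neither, then it needs proofs of size $2^{\Omega(n^{1/3})}$ for certain tautologies of size $O(n)$ that have polynomial-size proofs in SKS (Theorem 4.15).

The first result also shows that the tree-like monotone sequent calculus polynomially simulates LK on monotone sequents.

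Section 2 fixes notation. Section 3 proves the upper bound, by a recursion that replaces $n$ negations by two groups of about $n^{2/3}$ negations. Section 4 proves the lower bound, by interpreting structures as operators on a Hilbert space.

## 2 The Calculus of Structures

**Definition 2.1.** An *atom* is a variable or a negated variable. *Structures* are built from atoms and the *units* $\mathsf t,\mathsf f$ by $\vee$ and $\wedge$. (In [4] these connectives are written $[R,T]$ and $(R,T)$.) The negation $\bar R$ is defined by the De Morgan laws. Structures are *equivalent* modulo associativity, commutativity and

$$R\vee\mathsf f=R,\qquad R\wedge\mathsf t=R,\qquad \mathsf t\vee\mathsf t=\mathsf t,\qquad \mathsf f\wedge\mathsf f=\mathsf f .$$

A *context* $S\{\ \}$ is a structure with one hole.

**Definition 2.2.** System KS consists of *identity*, *weakening*, *contraction*, *switch* and *medial*:

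$$
\mathsf{ai}{\downarrow}\ \frac{S\{\mathsf t\}}{S\{a\vee\bar a\}}\qquad\quad
\mathsf{aw}{\downarrow}\ \frac{S\{\mathsf f\}}{S\{a\}}\qquad\quad
\mathsf{ac}{\downarrow}\ \frac{S\{a\vee a\}}{S\{a\}}
$$

$$
\mathsf s\ \frac{S\{(R\vee U)\wedge T\}}{S\{(R\wedge T)\vee U\}}\qquad\quad
\mathsf m\ \frac{S\{(R\wedge U)\vee(T\wedge V)\}}{S\{(R\vee T)\wedge(U\vee V)\}}\quad.
$$

System SKS is KS together with the three up-rules. The *general* form of an atomic rule has an arbitrary structure in place of $a$.

**Definition 2.3.** A *derivation* from $A$ to $B$ is a sequence of structures, its *lines*, that starts with $A$ and ends with $B$, and in which each line follows from the previous one by a rule or by equivalence. A *proof* is a derivation from $\mathsf t$. The *size* of a structure or derivation is its number of occurrences of atoms and units. One system *polynomially simulates* another if proofs in the second can be turned into proofs in the first, with the same conclusion, in polynomial time.

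We use the following known facts without further comment.

**Proposition 2.4** ([4, 6]).

1. SKS and Frege systems polynomially simulate each other.
2. Each general rule is derivable, at polynomial cost, from its atomic form, switch and medial.
3. In SKS, a proof of $\bar A\vee B$ yields a derivation from $A$ to $B$ at polynomial cost.
4. (*Super switch.*) There are derivations in $\{\mathsf s\}$ from $R\wedge S\{\mathsf t\}$ to $S\{R\}$ and from $S\{R\}$ to $R\vee S\{\mathsf f\}$. In each, the number of switches is at most the size of $S\{\mathsf t\}$.

## 3 Eliminating the Cut

### 3.1 Monotone Derivations

**Definition 3.1.** A structure is *monotone* if it has no negated variables. A derivation is *monotone* if its lines are monotone and it uses only switch, medial, and the general forms of weakening, co-weakening, contraction and co-contraction. We write $A\vdash B$ for a monotone derivation from $A$ to $B$.

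Substituting monotone structures of size at most $z$ for variables multiplies the size of a monotone derivation by at most $z$. Putting it into a monotone context of size at most $z$ multiplies its size by at most $z+1$. Sizes add under concatenation. It will be important that all these costs are *linear* in the size of the derivation.

Both distributive laws have monotone derivations, using two switches and a contraction or a co-contraction. Consequently every valid implication $A\to B$ between monotone structures has a monotone derivation: expand $A$ into disjunctive normal form, and derive $B$ from each term by induction on $B$. Induction on a monotone $R$ also gives a derivation of polynomial size

$$R\ \vdash\ x\vee R[x/\mathsf f]. \tag{1}$$

The following theorem is the only deep result used in this section. Jeřábek obtained it by formalising the Ajtai–Komlós–Szemerédi sorting network, under an assumption on expanders that was proved in [8].

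**Theorem 3.2** ([8, 19]). There are monotone structures $T^n_0=\mathsf t,\ T^n_1,\dots,T^n_n,\ T^n_{n+1}=\mathsf f$ in the variables $x_1,\dots,x_n$ such that these structures, and Frege proofs of the implications

$$x_i\wedge T^n_k[x_i/\mathsf f]\ \to\ T^n_{k+1}\qquad(1\le i\le n,\ \ 0\le k\le n), \tag{2}$$

can be constructed in time $n^{O(1)}$.

The structure $T^n_k$ says that at least $k$ variables are true. The usual formulation gives proofs of $T^n_0$, of $\neg T^n_{n+1}$ and of $T^n_k[x_i/\mathsf f]\to T^n_{k+1}[x_i/\mathsf t]$, from which ours is immediate.

**Definition 3.3.** $P(n)$ is the least number such that, for every number of variables up to $n$, all implications (2) have monotone derivations of size at most $P(n)$.

Our aim is to bound $P$ by a polynomial. The next two lemmas are the method of [2, 7, 18], which rests on Berkowitz's pseudo-complements [3]. We need it for negations of arbitrary structures, and with the dependence on $P$ made explicit.

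**Lemma 3.4.** Let $A,B$ be monotone structures whose variables are among $x_1,\dots,x_n$, and let $A\to B$ have a Frege proof of size $Z$. With new variables $x'_i$, there is a derivation of size $(Z+n)^{O(1)}$

$$A\wedge\bigwedge_i(x_i\vee x'_i)\ \vdash\ B\vee\bigvee_i(x_i\wedge x'_i).$$

*Proof.* Call the big conjunction $H$ and the big disjunction $K$. Take a derivation from $A$ to $B$ in SKS of size $Z^{O(1)}$. Replace any additional variables in it by $x_1$, and then replace each $\bar x_i$ by $x'_i$. Put all lines into the context $K\vee(H\wedge\{\ \})$.

Only the identities and cuts need repair. For an identity, copy the required clause of $H$ by co-contraction and move the copy into place by super switch. For a cut, move $x_i\wedge x'_i$ out by super switch and contract it into $K$. Finally, introduce $K$ at the top by weakening and remove $H$ at the bottom by co-weakening. ∎

**Lemma 3.5.** Let $A,B,X_1,\dots,X_r$ be monotone structures of size at most $z$, where $z\geq\max(r,2)$. Suppose that they do not contain the variables $u_1,\dots,u_r$, and that there is a derivation of size $Z$

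$$A\wedge\bigwedge_i(X_i\vee u_i)\ \vdash\ B\vee\bigvee_i(X_i\wedge u_i).$$

Then there is a derivation $A\vdash B$ of size $z^{O(1)}(Z+P(r))$.

*Proof.* Let $C_k$ and $U_{k,i}$ result from $T^r_k$ and $T^r_k[x_i/\mathsf f]$ by substituting $X_1,\dots,X_r$ for $x_1,\dots,x_r$. For $0\le k\le r$ we have

$$A\wedge C_k\ \vdash\ A\wedge\bigwedge_i(X_i\vee U_{k,i})\ \vdash\ B\vee\bigvee_i(X_i\wedge U_{k,i})\ \vdash\ B\vee C_{k+1}.$$

The first part uses co-contraction and (1). The second is the given derivation with $U_{k,i}$ substituted for $u_i$. The third uses (2) and contraction. Using this derivation once, we obtain

$$B\vee(A\wedge C_k)\ \vdash\ B\vee(A\wedge A\wedge C_k)\ \vdash\ B\vee\big(A\wedge(B\vee C_{k+1})\big)\ \vdash\ B\vee(A\wedge C_{k+1}).$$

Concatenate these for $k=0,\dots,r$. Since $C_0=\mathsf t$ and $C_{r+1}=\mathsf f$, the result leads from $B\vee A$ to $B$, and one weakening completes it. We have used $r+1$ copies of the given derivation and $r(r+1)$ derivations of (2), each under a substitution and in a context of size $z^{O(1)}$. The other steps have total size $z^{O(1)}$. ∎

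### 3.2 Reducing the Number of Negations

Applying these lemmas to (2) directly bounds $P(n)$ only in terms of $P(n)$. To make progress, we sort the variables in blocks, and we locate the last true entry of each sorted block by a coarse search followed by a fine one. Inverting a sorted sequence with few negations is an idea from circuit complexity [15]. The passage from $n$ to $n^{2/3}$ was suggested by Leighton's columnsort [21].

**Lemma 3.6.** Let $m\ge2$, let $A,B$ be monotone structures with at most $m(m^2-1)$ variables altogether, and let $A\to B$ have a Frege proof of size $Z$. Then there is a derivation $A\vdash B$ of size $(Z+m)^{O(1)}P(m^2)$.

*Proof.* Adding unused variables if necessary, divide the variables into $m$ blocks of $m^2-1$ each. Let $Y_{j,k}$ be $T^{m^2-1}_k$ applied to block $j$, so that $Y_{j,0}=\mathsf t$ and $Y_{j,m^2}=\mathsf f$. Take new variables $u_{j,a}$ and $v_{j,b}$ for $1\le j,a,b\le m$. For $0\le b\le m$ put

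$$G_{j,b}=\bigvee_{a=1}^m\big(u_{j,a}\wedge Y_{j,(a-1)m+b}\big).$$

We intend $u_{j,a}$ to be the negation of $Y_{j,am}$, and $v_{j,b}$ that of $G_{j,b}$. Accordingly, with all indices ranging from $1$ to $m$, put

$$
\begin{aligned}
H_1&=\bigwedge_{j,a}(Y_{j,am}\vee u_{j,a}), & K_1&=\bigvee_{j,a}(Y_{j,am}\wedge u_{j,a}),\\
H_2&=\bigwedge_{j,b}(G_{j,b}\vee v_{j,b}), & K_2&=\bigvee_{j,b}(G_{j,b}\wedge v_{j,b}).
\end{aligned}
$$

For a variable $x$ in block $j$ put

$$N_x=\bigvee_{a,b=1}^m\big(u_{j,a}\wedge v_{j,b}\wedge Y_{j,(a-1)m+b-1}[x/\mathsf f]\big).$$

We show that $N_x$ serves as a negation of $x$, in the sense that there are derivations of size $m^{O(1)}P(m^2)$

$$x\wedge N_x\ \vdash\ K_2\qquad\text{and}\qquad H_1\wedge H_2\ \vdash\ K_1\vee x\vee N_x. \tag{3}$$

For the first, distribute $x$ over $N_x$. By (2), the disjunct with indices $a,b$ yields $u_{j,a}\wedge v_{j,b}\wedge Y_{j,(a-1)m+b}$. Weakening gives $G_{j,b}\wedge v_{j,b}$ and then $K_2$. Contract the copies of $K_2$.

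For the second, observe that switches alone give, for any monotone $C_0,\dots,C_m$ and $w_1,\dots,w_m$,

$$C_0\wedge\bigwedge_{l=1}^m(C_l\vee w_l)\ \vdash\ \bigvee_{l=1}^m(C_{l-1}\wedge w_l)\vee C_m .$$

With $C_l=Y_{j,lm}$ and $w_l=u_{j,l}$, this gives $H_1\vdash G_{j,0}$. With $C_l=G_{j,l}$ and $w_l=v_{j,l}$, it then gives

$$H_1\wedge H_2\ \vdash\ \bigvee_{b=1}^m(G_{j,b-1}\wedge v_{j,b})\vee G_{j,m}.$$

Now $G_{j,m}\vdash K_1$ by weakening. Also $G_{j,b-1}\wedge v_{j,b}\vdash x\vee N_x$, by distributing $v_{j,b}$ and applying (1) to each $Y_{j,(a-1)m+b-1}$. This proves (3).

Substitute $N_x$ for $x'$ in the derivation of Lemma 3.4. Together with (3) this gives

$$
\begin{aligned}
A\wedge H_1\wedge H_2\ &\vdash\ K_1\vee\Big(A\wedge\bigwedge_x(x\vee N_x)\Big)\\
&\vdash\ K_1\vee B\vee\bigvee_x(x\wedge N_x)\ \ \vdash\ \ B\vee K_1\vee K_2 ,
\end{aligned}
$$

of size $(Z+m)^{O(1)}P(m^2)$.

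The $m^2$ variables $v_{j,b}$ do not occur in $A\wedge H_1$, in $B\vee K_1$ or in any $G_{j,b}$. So Lemma 3.5 gives $A\wedge H_1\vdash B\vee K_1$. The $m^2$ variables $u_{j,a}$ do not occur in $A$, in $B$ or in any $Y_{j,am}$. So a second application gives $A\vdash B$. Each application adds $P(m^2)$ to the size and multiplies it by $(Z+m)^{O(1)}$. ∎

**Theorem 3.7.** A Frege proof of an implication $A\to B$ between monotone structures can be transformed in polynomial time into a monotone derivation from $A$ to $B$.

*Proof.* Apply Lemma 3.6 to the Frege proofs of (2), with $m=\lceil n^{1/3}\rceil+1$. Then $m(m^2-1)\ge n$, and $m^2\le n^{3/4}$ for large $n$. So there are constants $c,n_0$ with

$$P(n)\le n^c\,P(\lfloor n^{3/4}\rfloor)\qquad(n>n_0).$$

By induction, $P(n)\le P(n_0)\,n^{4c}$. The construction is explicit, and the derivations for $n$ variables are built from those for $m^2-1$ and $m^2$ variables. Hence a recurrence of the same form bounds its running time. Now apply Lemma 3.6 to the given proof. ∎

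**Corollary 3.8.** The tree-like monotone sequent calculus polynomially simulates LK on monotone sequents.

*Proof.* Read a sequent as an implication and apply Theorem 3.7. If $L,L'$ are consecutive lines of a monotone derivation, then the sequent $L\Rightarrow L'$ has a tree-like monotone proof of polynomial size. Join these proofs by cuts, using each once. ∎

### 3.3 Admissibility of the Cut in Polynomial Time

It remains to remove co-weakening. This is known to be cheap [17], and we include the short argument.

**Lemma 3.9.** Co-weakening can be eliminated from a cut-free proof in SKS in polynomial time, without introducing cuts or new co-contractions.

*Proof.* Trace the atom occurrences downwards through the proof. Replace by $\mathsf t$ each occurrence that has no descendant in the conclusion. Switch, medial and equivalence steps remain correct. Every co-weakening becomes an equivalence, and so does every contraction or co-contraction in which an active atom is replaced. An identity in which an active atom is replaced becomes an equivalence or the weakening from $\mathsf t\vee\mathsf f$ to $\mathsf t\vee a$. A weakening whose atom is replaced leads from $\mathsf f$ to $\mathsf t$. Up to equivalence, this is the switch from $(\mathsf t\vee\mathsf t)\wedge\mathsf f$ to $(\mathsf t\wedge\mathsf f)\vee\mathsf t$. ∎

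**Theorem 3.10.** Both $\mathsf{KS}\cup\{\mathsf{ac}{\uparrow}\}$ and $\mathsf{KS}\cup\{\mathsf{ai}{\uparrow}\}$ polynomially simulate SKS.

*Proof.* Let a proof of $R$ in SKS be given. Let $R'$ result from $R$ by replacing each $\bar x_i$ by a new variable $y_i$. The clause $x_i\vee y_i$ gives $\bar x_i\to y_i$, and $R'$ is monotone. So we obtain in polynomial time a Frege proof of

$$\bigwedge_i(x_i\vee y_i)\to R'.$$

Apply Theorem 3.7, substitute $\bar x_i$ for $y_i$, and derive the premise by identities. Reduce the general rules to atomic form and apply Lemma 3.9. The result is a proof of $R$ in $\mathsf{KS}\cup\{\mathsf{ac}{\uparrow}\}$.

For the second system it suffices to derive co-contraction. Two identities, two switches and a contraction prove $\bar a\vee(a\wedge a)$. A switch and a cut then lead from $a\wedge(\bar a\vee(a\wedge a))$ to $a\wedge a$. ∎

## 4 Eliminating Co-Contraction

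Our hard tautologies say that a system of linear equations over the circle $\mathbb R/\mathbb Z$ has no approximate solution. We first define them and show that they are easy for SKS. Next we show that short proofs in KS are almost sound for an interpretation by operators that need not commute. Finally we construct operators that solve the equations at one particular vector.

### 4.1 The Tautologies

Consider a two-dimensional simplicial complex with vertex set $V$, edge set $E$ and triangle set $F$. We identify sets with vectors over $\mathbb F_2$. For $S\subseteq V$, let $\delta S$ be the set of edges with exactly one end in $S$. For $\xi\subseteq E$, let $\delta\xi$ be the set of triangles with an odd number of edges in $\xi$. If $\delta\xi=0$ then $\xi$ is a *cocycle*. We use the existence of cosystolic expanders of bounded degree.

**Theorem 4.1** (Kaufman, Kazhdan and Lubotzky [20]; see also [13]). There are integers $C\ge1$ and $D\ge3$, and complexes with arbitrarily large $n=|V|$, with the following properties. Each vertex lies in at most $D$ edges, each edge lies in at most $D-2$ triangles, and:

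- **(E1)** $\min(|S|,n-|S|)\le C|\delta S|$ for all $S\subseteq V$;
- **(E2)** for each $\xi\subseteq E$ there is $\xi'\subseteq E$ with $\delta\xi'=\delta\xi$ and $|\xi'|\le C|\delta\xi|$;
- **(E3)** each cocycle with fewer than $n/C$ edges is of the form $\delta S$.

The cited papers use a weighted norm. For bounded degree it is within a constant factor of cardinality divided by $n$.

Fix such a complex with $n$ large. Orient its edges and triangles. The incidence numbers $[e:v]$ and $[\sigma:e]$ lie in $\{0,1,-1\}$ and satisfy

$$\sum_{e\in E}[\sigma:e]\,[e:v]=0\qquad(\sigma\in F,\ v\in V). \tag{4}$$

Fix a vertex $v_0$. Put $b_{v_0}=1$, and $b_v=0$ for all other vertices.

**Definition 4.2.** The set of *sites* is $I=E\cup F$. The *constraints* are the following equations in unknowns $x_i\in\mathbb R/\mathbb Z$, $i\in I$:

$$2x_e-\sum_\sigma[\sigma:e]\,x_\sigma=0\quad(e\in E),\qquad\qquad\sum_e[e:v]\,x_e=\frac{b_v}2\quad(v\in V).$$

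We write a constraint as $c\cdot x=\beta$ with $c\in\mathbb Z^I$. Note that $\sum_i|c_i|\le D$.

Let $|y|_\circ$ be the distance from $y$ to the nearest integer. Put $q=8D^2$ and $Q=\{0,\frac1q,\dots,\frac{q-1}q\}$. A tuple $\alpha\in Q^{\operatorname{supp}c}$ is *bad* for the constraint if $|c\cdot\alpha-\beta|_\circ>1/(4D)$. With variables $p_{i,\gamma}$ for $i\in I$ and $\gamma\in Q$, define

$$\Phi_n=\bigvee_{i\in I}\ \bigwedge_{\gamma\in Q}\bar p_{i,\gamma}\ \ \vee\ \ \bigvee_{(c,\beta)}\ \bigvee_{\alpha\text{ bad}}\ \bigwedge_{i\in\operatorname{supp}c}p_{i,\alpha_i}.$$

This is a disjunction of $O(n)$ conjunctions of bounded size.

**Proposition 4.3.** $\Phi_n$ has a proof in SKS of size $n^{O(1)}$.

*Proof.* Suppose that $\Phi_n$ is false. Let $r_i$ be the least $\gamma\in Q$ for which $p_{i,\gamma}$ is true. No restriction of $r$ is bad. So for each edge $e$ there is a unique integer $t_e$ with

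$$\Big|\,r_e-\frac{t_e}2-\frac12\sum_\sigma[\sigma:e]\,r_\sigma\Big|\le\frac1{8D}.$$

By (4), the number $\sum_e[e:v]r_e$ is within $1/8$ of $\frac12\sum_e[e:v]t_e$. Modulo $1$, it is also within $1/(4D)$ of $b_v/2$. Hence

$$\sum_{e\ni v}t_e\equiv b_v\pmod 2\qquad(v\in V). \tag{5}$$

Summing over $v$ gives $0\equiv1$.

To formalise this, note that the parity of $t_e$ is a Boolean function of boundedly many variables, extended arbitrarily where it is undefined. Each congruence (5) follows from boundedly many clauses of $\bar\Phi_n$, so it has a Frege derivation of bounded size from them. The congruences form a substitution instance of Tseitin's formula on a graph of bounded degree, which has a Frege refutation of polynomial size [23]. ∎

### 4.2 Structures as Operators

In this subsection, operators are bounded linear operators on a complex Hilbert space. We write $\operatorname{Re}J=(J+J^*)/2$, and $\le$ is the usual order on self-adjoint operators. An operator is *strictly positive* if it is self-adjoint and at least some positive multiple of the identity.

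The *parallel sum* of strictly positive operators, studied by Anderson and Duffin [1], is

$$a:b=(a^{-1}+b^{-1})^{-1}.$$

Put $X=a^{-1}(a:b)$ and $Y=b^{-1}(a:b)$. Then $X+Y=1$ and $X^*a=Y^*b=a:b$. So for every operator $J$,

$$(a:b)\,J=X^*(aJ)X+Y^*(bJ)Y. \tag{6}$$

If $y=Xx+w$ and $z=Yx-w$, then $\langle y,ay\rangle+\langle z,bz\rangle=\langle x,(a:b)x\rangle+\langle w,(a+b)w\rangle$. This gives the standard formula

$$\langle x,(a:b)x\rangle=\min_{y+z=x}\big(\langle y,ay\rangle+\langle z,bz\rangle\big). \tag{7}$$

Adjoin a least element $0$ and a greatest element $\infty$ to the strictly positive operators. Put $0+a=a$, $\infty+a=\infty$, $0^{-1}=\infty$ and $\infty^{-1}=0$. Then sum and parallel sum are associative, commutative and monotone.

**Definition 4.4.** A *valuation* assigns to each atom $p$ a strictly positive operator $[\![p]\!]$. These operators are its *generators*. The *value* of a structure is given by

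$$[\![\mathsf f]\!]=0,\qquad[\![\mathsf t]\!]=\infty,\qquad[\![R\vee U]\!]=[\![R]\!]+[\![U]\!],\qquad[\![R\wedge U]\!]=[\![R]\!]:[\![U]\!].$$

A value is *proper* if it is neither $0$ nor $\infty$.

Equivalent structures have the same value.

**Lemma 4.5.** Weakening and medial do not decrease the value of a line. Neither does a switch in which one of $R,U,T$ has an improper value.

*Proof.* By monotonicity we can ignore the context. The case of weakening is clear. For medial we need

$$(a:b)+(c:d)\le(a+c):(b+d).$$

For proper values this is the series-parallel inequality of [1]. It follows from (7), because a sum of minima is at most the minimum of the sum. If $a=0$ it says $c:d\le c:(b+d)$, and if $a=\infty$ it says $b+(c:d)\le b+d$. Both hold, and the other improper cases are symmetric.

For switch we need $(a+b):c\le(a:c)+b$. The two sides are equal if $b=0$ or $c=\infty$. The inequality is trivial if $b=\infty$ or $c=0$. For $a=0$ it says $b:c\le b$, and for $a=\infty$ it says $c\le c+b$. ∎

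For proper values, switch is not sound in general. We will see that it is almost sound if $\operatorname{Re}(ab^{-1}c)$ is almost positive for all values $a,b,c$. The main point is that this condition passes from the generators to all values with only a polynomial loss, whatever the depth of the structures.

Errors are measured against a strictly positive operator $W$. Write $\langle x,y\rangle_W=\langle x,Wy\rangle$, and $\|\cdot\|_W$ for the corresponding norms of vectors and operators. Thus $J^*WJ\le\|J\|_W^2\,W$.

**Definition 4.6.** A strictly positive operator $a$ is *$N$-tame* if, for all $x$,

$$N\operatorname{Re}\langle x,ax\rangle_W\ \ge\ \max\big(\|x\|_W^2,\ \|ax\|_W^2\big).$$

**Lemma 4.7.** If $a$ is $N$-tame, then so is $a^{-1}$, and

$$\|a\|_W\le N,\qquad\|a^{-1}\|_W\le N,\qquad W/N\le\operatorname{Re}(aW)\le NW. \tag{8}$$

If in addition $b$ is $N'$-tame, then $a+b$ and $a:b$ are $(N+N')$-tame.

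*Proof.* The definition is symmetric in $x$ and $ax$, which gives the claim about $a^{-1}$. The bounds (8) follow from the definition and the Cauchy–Schwarz inequality, since $\operatorname{Re}\langle x,ax\rangle_W=\langle x,\operatorname{Re}(aW)x\rangle$. For the sum,

$$\operatorname{Re}\langle x,(a+b)x\rangle_W\ge\frac{\|ax\|_W^2}N+\frac{\|bx\|_W^2}{N'}\ge\frac{\|(a+b)x\|_W^2}{N+N'},$$

and the lower bound $\|x\|_W^2/(N+N')$ is clear. The parallel sum is composed of inverses and a sum. ∎

For the rest of this subsection, fix a valuation, the operator $W$, and numbers $M\ge1$ and $\varepsilon\ge0$ such that:

- **(V1)** $[\![p]\!]+[\![\bar p]\!]\ge1$ for all atoms $p$;
- **(V2)** every generator is $M$-tame;
- **(V3)** $\operatorname{Re}(ab^{-1}c)\ge-\varepsilon W$ for all generators $a,b,c$.

Fix an integer $s\ge1$ and put $N=sM$. Let $\mathcal G$ be the set of generators. Let $\mathcal V$ be the set of proper values of structures with at most $s$ atom occurrences. Each member of $\mathcal V$ is built from at most $s$ occurrences of generators by sums and parallel sums, so it is $N$-tame.

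**Lemma 4.8.** For all $a,b,c\in\mathcal V$ we have $\operatorname{Re}(ab^{-1}c)\ge-\varepsilon N^{14}W$.

*Proof.* Say that a triple $(a,b,c)\in\mathcal V^3$ has *defect* $\eta$ if $\operatorname{Re}(ab^{-1}c)\ge-\eta W$. We use two observations.

*Extension.* If $(g,b,c)$ has defect $\eta$ for all $g\in\mathcal G$, then $(a,b,c)$ has defect $\eta N^2$ for all $a\in\mathcal V$. To see this, put $J=b^{-1}c+\eta NW$. By (8), $\operatorname{Re}(gJ)\ge0$ for all generators $g$. The property $\operatorname{Re}(aJ)\ge0$ is preserved by sums, and by (6) it is preserved by parallel sums. So it holds for all $a\in\mathcal V$, and

$$\operatorname{Re}(ab^{-1}c)\ge-\eta N\operatorname{Re}(aW)\ge-\eta N^2W.$$

*Rotation.* If $(a,b,c)$ has defect $\eta$, then $(b,c,a)$ has defect $\eta N^4$. Indeed, for $J=c^{-1}b$ we have $J^*(ab^{-1}c)J=bc^{-1}a$ and $\|J\|_W\le N^2$.

Start from (V3), and extend and rotate alternately. This takes us through the following sets of triples:

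$$\mathcal{GGG}\to\mathcal{VGG}\to\mathcal{GGV}\to\mathcal{VGV}\to\mathcal{GVV}\to\mathcal{VVV}.$$

The defect is multiplied by $N^{2+4+2+4+2}$. ∎

**Lemma 4.9.** Let $L'$ follow from $L$ by a switch, where $L$ has at most $s$ atom occurrences. Then either $[\![L]\!]\le[\![L']\!]$, or both values are proper and

$$[\![L]\!]\le[\![L']\!]+2\varepsilon N^{20}W.$$

*Proof.* By Lemma 4.5 we may assume that the switch replaces a value $d=(a+b):c$ by $d'=(a:c)+b$, where $a,b,c\in\mathcal V$. Put $X=a^{-1}(a:c)$ and $J=c^{-1}a$. Then $X^{-1}=1+J$ and $\|X\|_W\le N^2$. By (7) and (6),

$$d\ \le\ X^*(a+b)X+(1-X)^*c\,(1-X)\ =\ (a:c)+X^*bX.$$

By Lemma 4.8,

$$b-X^*bX=X^*\big(2\operatorname{Re}(bJ)+J^*bJ\big)X\ \ge\ -2\varepsilon N^{14}X^*WX\ \ge\ -2\varepsilon N^{18}W.$$

So $d\le d'+2\varepsilon N^{18}W$. Put $K=1+2\varepsilon N^{19}W$. Then (8) gives

$$d\le\operatorname{Re}(d'K). \tag{9}$$

We claim that (9) passes through the context without loss. Let $h\in\mathcal V$ be the value of the other argument of the next connective. Since $h\le\operatorname{Re}(hK)$, we have $d+h\le\operatorname{Re}((d'+h)K)$. If $X',Y'$ are the operators of (6) for $d':h$, then

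$$d:h\ \le\ X'^*dX'+Y'^*hY'\ \le\ X'^*\operatorname{Re}(d'K)X'+Y'^*\operatorname{Re}(hK)Y'\ =\ \operatorname{Re}\big((d':h)K\big).$$

If the other argument has an improper value, then it either leaves $d$ and $d'$ unchanged or makes the two values equal.

Hence either $[\![L]\!]=[\![L']\!]$, or both are proper and $[\![L]\!]\le\operatorname{Re}([\![L']\!]K)$. In the second case (8) gives the result. ∎

**Theorem 4.10.** Assume (V1)–(V3), and let $\psi$ be a unit vector with $\langle\psi,W\psi\rangle\le1$. If a structure $\Phi$ with proper value has a proof in KS of size $s$, then

$$1\ \le\ s^2\,\langle\psi,[\![\Phi]\!]\psi\rangle+4\varepsilon s^{22}M^{20}.$$

*Proof.* First move the identities to the top, as in [4]. That is, start from the conjunction of all the disjunctions $p\vee\bar p$ that they introduce. Carry the unused ones along as conjuncts, and move each into place by super switch when it is needed. This adds at most $s$ switches, so there are at most $2s$ in all.

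Next remove the contractions. Call an atom occurrence *initial* if it lies in the new premise or is introduced by a weakening. There are at most $s$ initial occurrences, and each has exactly one descendant in each later line. Replace every atom occurrence by a disjunction of copies of it, one for each initial occurrence from which it descends. Contractions become equivalences, and the other steps remain correct.

We now have a derivation in $\{\mathsf s,\mathsf m,\mathsf{aw}{\downarrow}\}$ whose lines have at most $s$ atom occurrences. By (V1), its premise has value at least $1/s$. Its conclusion is $\Phi$ with each atom replaced by at most $s$ copies, so its value is at most $s[\![\Phi]\!]$.

By Lemmas 4.5 and 4.9, the number $\langle\psi,[\![L]\!]\psi\rangle\in[0,\infty]$ decreases along the lines $L$ only at switches, and each time by at most $2\varepsilon N^{20}$. Therefore

$$1/s\ \le\ s\,\langle\psi,[\![\Phi]\!]\psi\rangle+4s\,\varepsilon\,(sM)^{20}.\qquad∎$$

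**Remark 4.11.** Co-contraction halves a value, since $a:a=a/2$. The argument therefore gives nothing for $\mathsf{KS}\cup\{\mathsf{ac}{\uparrow}\}$, where such losses can multiply along the proof.

### 4.3 Locally Commuting Operators

We now attach a unitary operator to each site. The signs that we use are those of Grigoriev's degree lower bound for Tseitin's formulae [16]. Cosystolic expansion was applied to such degree bounds in [12], and almost commuting operators were built from solutions of semidefinite relaxations in [9].

For a cocycle $\zeta$, put $\chi(\zeta)=-1$ if $\zeta=\delta S$ for some $S$ with $|S|<n/3$ and $v_0\in S$. Otherwise put $\chi(\zeta)=1$. Call a cocycle *small* if it has fewer than $n/(3C)$ edges. By (E3) and (E1), a small cocycle is $\delta S$ for exactly one $S$ with $|S|<n/3$. It follows that

$$\chi(\zeta)\chi(\zeta')=\chi(\zeta+\zeta')\qquad\text{if }\zeta,\ \zeta',\ \zeta+\zeta'\text{ are small.} \tag{10}$$

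Indeed, the sum of the three corresponding vertex sets has empty coboundary and fewer than $n$ elements, so it is empty by (E1).

For each site $i$ define $z_i\in\mathbb Z^F$ and $\iota_i\in\mathbb F_2^E$ as follows:

- For an edge $e$, let $z_e=([\sigma:e])_{\sigma\in F}$ and $\iota_e=\{e\}$.
- For a triangle $\sigma$, let $z_\sigma$ be twice the unit vector at $\sigma$, and let $\iota_\sigma=0$.

In both cases $\|z_i\|_1\le D$ and $\delta\iota_i=z_i\bmod2$. For $c\in\mathbb Z^I$ put $z(c)=\sum c_iz_i$ and $\iota(c)=\sum c_i\iota_i$.

Let $\Gamma\subseteq\mathbb Z^F$ be the group generated by the $z_i$. For $k\in\Gamma$, let $\operatorname{odd}(k)$ be its number of odd coordinates. By (E2), we can choose $\xi(k)\subseteq E$ with

$$\delta\xi(k)=k\bmod2,\qquad|\xi(k)|\le C\operatorname{odd}(k).$$

**Definition 4.12.** Our Hilbert space is $\ell^2(\Gamma)$, with orthonormal basis $|k\rangle$ for $k\in\Gamma$. Put $\psi=|0\rangle$. For each site $i$ define a unitary operator by

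$$U_i|k\rangle=\chi\big(\xi(k)+\iota_i+\xi(k+z_i)\big)\,|k+z_i\rangle .$$

The argument of $\chi$ is a cocycle. The inverse $U_i^{-1}$ is given by the same formula with $-z_i$ in place of $z_i$.

For $I'\subseteq I$, let $\Gamma_{I'}$ be the group generated by the $z_i$ with $i\in I'$. Then $\ell^2(\Gamma)$ is the orthogonal sum of the spaces $\ell^2(\Omega)$, where $\Omega$ ranges over the cosets of $\Gamma_{I'}$. Each of these is invariant under $U_i^{\pm1}$ for $i\in I'$. Put $R=n/(7C^2)$, and write $\mathbf e(y)=\exp(2\pi\sqrt{-1}\,y)$.

**Lemma 4.13.** Let $|I'|\le D$, and let $\Omega$ be a coset of $\Gamma_{I'}$ that contains some $k$ with $\operatorname{odd}(k)\le R$. Then the $U_i$ with $i\in I'$ commute on $\ell^2(\Omega)$. If $I'$ is the support of a constraint $c\cdot x=\beta$, then also $\prod_iU_i^{c_i}=\mathbf e(\beta)$ on $\ell^2(\Omega)$.

*Proof.* Every $k\in\Omega$ has $\operatorname{odd}(k)\le R+D^2$. So for $k\in\Omega$ and any $c\in\mathbb Z^{I'}$, the cocycle $\xi(k)+\iota(c)+\xi(k+z(c))$ has at most $2C(R+D^2)+D$ edges. It is therefore small, since $n$ is large. By (10) and induction on length, any product of operators $U_i^{\pm1}$ with $i\in I'$, in which the exponents of each $U_i$ add up to $c_i$, maps $|k\rangle$ to

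$$\chi\big(\xi(k)+\iota(c)+\xi(k+z(c))\big)\,|k+z(c)\rangle .$$

This depends only on $c$, so the operators commute.

For an edge constraint we have $z(c)=0$ and $\iota(c)=0$, so the product is $1$. For the constraint of a vertex $v$ we have $z(c)=0$ by (4), and $\iota(c)=\delta\{v\}$. So the product is $\chi(\delta\{v\})=(-1)^{b_v}$. ∎

Let $T\ge1$ be an integer, to be chosen later. For $\gamma\in Q$ define Laurent polynomials in a complex variable $w$:

$$h^\pm_\gamma(w)=2\pm\frac{\mathbf e(-\gamma)\,w+\mathbf e(\gamma)\,w^{-1}}2,\qquad\qquad g^\pm_\gamma(w)=\left(\frac{h^\pm_\gamma(w)}{2\pm\cos(2\pi/q)}\right)^{T}.$$

At $w=\mathbf e(y)$ we have $h^\pm_\gamma=2\pm\cos2\pi(y-\gamma)$. So $3^{-T}\le g^\pm_\gamma\le3^T$ on the unit circle. Moreover, for a constant $\lambda<1$ that depends only on $q$,

$$
\begin{aligned}
g^+_\gamma&\ge1\ \text{ if }|y-\gamma|_\circ\le\tfrac1q, &\qquad g^+_\gamma&\le\lambda^T\ \text{ if }|y-\gamma|_\circ\ge\tfrac2q,\\
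g^-_\gamma&\ge1\ \text{ if }|y-\gamma|_\circ\ge\tfrac1q, &\qquad g^-_\gamma&\le\lambda^T\ \text{ if }|y-\gamma|_\circ\le\tfrac1{2q}.
\end{aligned} \tag{11}
$$

Our valuation is

$$[\![p_{i,\gamma}]\!]=g^+_\gamma(U_i),\qquad[\![\bar p_{i,\gamma}]\!]=g^-_\gamma(U_i).$$

Put $\tau=1/(4DT)$ and $\Lambda=(\cosh\tau)^R$. Let $W$ be the diagonal operator with entries

$$W(k)=\Big(\frac1{W_0(k)}+\frac1\Lambda\Big)^{-1},\qquad\text{where}\quad W_0(k)=\prod_{\sigma\in F}\cosh(\tau k_\sigma).$$

Then $\frac12\le W\le\Lambda$ and $\langle\psi,W\psi\rangle\le1$.

**Lemma 4.14.** Conditions (V1)–(V3) hold with $M=96^T$ and $\varepsilon=2M/\Lambda$.

*Proof.* Condition (V1) follows from (11) and the spectral theorem.

For (V2), let $g(U_i)$ be a generator and let $h$ be the corresponding $h^\pm_\gamma$. Let $|w|=1$, and let $\rho>0$ satisfy $|\ln\rho|\le1/(8T)$. Then $|h(\rho w)-h(w)|\le1/(4T)$ and $h(w)\ge1$. So $g(\rho w)=g(w)(1+\eta)^T$ for some complex $\eta$ with $|\eta|\le1/(4T)$. Since $|(1+\eta)^T-1|\le\exp(1/4)-1<1/2$, we obtain $\operatorname{Re}g(\rho w)\ge6^{-T}$. As $U_i$ is unitary, this means

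$$\operatorname{Re}g(\rho U_i)\ge6^{-T}. \tag{12}$$

We now work with finitely supported vectors, a class that all the following maps preserve. For $\theta\in\{\tau,-\tau\}^F$ let $\Delta_\theta|k\rangle=\exp(\theta\cdot k/2)\,|k\rangle$. The diagonal map $W_0$ is the average of $\Delta_\theta^2$ over all $\theta$. Also

$$\Delta_\theta\,g(U_i)=g(\rho U_i)\,\Delta_\theta,\qquad\text{where }\rho=\exp(\theta\cdot z_i/2),$$

and $|\ln\rho|\le D\tau/2=1/(8T)$. Put $a=g(U_i)-6^{-T}$, so that $a\ge0$. Applying (12) to $\Delta_\theta x$ and averaging over $\theta$ gives

$$\operatorname{Re}\langle W_0x,ax\rangle\ge0.$$

Substitute $x=W_0^{-1}y$ and add $\Lambda^{-1}\langle y,ay\rangle\ge0$. This gives $\operatorname{Re}\langle y,aW^{-1}y\rangle\ge0$. Taking $y=Wx$, we conclude that

$$\operatorname{Re}\langle x,g(U_i)x\rangle_W\ge6^{-T}\|x\|_W^2 . \tag{13}$$

By density, (13) holds for all $x$.

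Next, $W_0(k\pm z_i)\le\exp(D\tau)\,W_0(k)$, and so the same holds for $W$. Hence $\|U_i^{\pm1}\|_W\le2$, which gives $\|h(U_i)\|_W\le4$ and $\|g(U_i)\|_W\le4^T$. Together with (13), this shows that $g(U_i)$ is $96^T$-tame.

For (V3), let $a,b,c$ be generators and let $I'$ be the set of their sites, so that $|I'|\le3\le D$. The operators $a,b,c,W$ all respect the decomposition by cosets $\Omega$ of $\Gamma_{I'}$, so we treat each coset separately. If $\Omega$ contains some $k$ with $\operatorname{odd}(k)\le R$, then $a,b,c$ commute on $\ell^2(\Omega)$ by Lemma 4.13, and $ab^{-1}c\ge0$ there. Otherwise $W_0\ge\Lambda$ on $\Omega$, so $W\ge\Lambda/2$ on $\ell^2(\Omega)$. Since $\|ab^{-1}c\|\le27^T\le M$, we have there

$$\operatorname{Re}(ab^{-1}c)\ge-M\ge-(2M/\Lambda)\,W.\qquad∎$$

### 4.4 The Lower Bound

**Theorem 4.15.** The tautologies $\Phi_n$ have size $O(n)$, and they have proofs of size $n^{O(1)}$ in $\mathsf{KS}\cup\{\mathsf{ac}{\uparrow}\}$. Every proof of $\Phi_n$ in $\mathsf{KS}$, or in $\mathsf{KS}\cup\{\mathsf{aw}{\uparrow}\}$, has size $2^{\Omega(n^{1/3})}$.

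*Proof.* The upper bound follows from Proposition 4.3 and Theorem 3.10. For the lower bound, Lemma 3.9 lets us restrict attention to KS. Take a proof of size $s$. We may assume that it contains only variables of $\Phi_n$, by replacing all others by one of them.

We claim that each disjunct $B$ of $\Phi_n$ satisfies $\langle\psi,[\![B]\!]\psi\rangle\le\lambda^T$. The parallel sum of positive numbers is at most their minimum. So for commuting generators it suffices that, at each point of the joint spectrum, one of them is at most $\lambda^T$.

Let $B=\bigwedge_\gamma\bar p_{i,\gamma}$. Its generators are functions of the single operator $U_i$. Every point of the circle is within $1/(2q)$ of some $\gamma\in Q$, so (11) gives the claim.

Let $B=\bigwedge_ip_{i,\alpha_i}$, where $\alpha$ is bad for $c\cdot x=\beta$, and put $I'=\operatorname{supp}c$. The space $\ell^2(\Gamma_{I'})$ contains $\psi$. By Lemma 4.13, the $U_i$ with $i\in I'$ commute on it, and each point $(\mathbf e(x_i))_{i\in I'}$ of their joint spectrum satisfies $c\cdot x=\beta$. If $|x_i-\alpha_i|_\circ<2/q$ held for all $i$, then

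$$|c\cdot\alpha-\beta|_\circ\le2D/q=1/(4D),$$

and $\alpha$ would not be bad. So $|x_i-\alpha_i|_\circ\ge2/q$ for some $i$, and again (11) gives the claim.

Summing over the disjuncts, we get $\langle\psi,[\![\Phi_n]\!]\psi\rangle\le O(n)\,\lambda^T$.

It remains to choose $T$. Since $\ln\cosh\tau\ge\tau^2/3$ for $0\le\tau\le1$,

$$\ln\Lambda\ \ge\ \frac{n}{336\,C^2D^2T^2}.$$

So for a small enough constant $\kappa>0$, the choice $T=\lfloor\kappa n^{1/3}\rfloor$ gives $\Lambda\ge2M^{22}$, that is, $\varepsilon\le M^{-21}$. Theorem 4.10 and Lemma 4.14 now yield

$$1\ \le\ O(n)\,s^2\lambda^T+4s^{22}\,96^{-T}.$$

One of the two terms is at least $1/2$. In either case $s\ge2^{\Omega(n^{1/3})}$. ∎

By Proposition 2.4, the same bound holds for the system KSg of [4], which has the general down-rules.

One of the decomposition theorems of [4] moves all co-contractions to the top of a derivation. This cannot be done efficiently within cut-free derivations.

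**Corollary 4.16.** There are monotone structures $A_n,B_n$ with a cut-free derivation in SKS from $A_n$ to $B_n$ of size $n^{O(1)}$, such that every cut-free derivation from $A_n$ to $B_n$ in which the co-contractions precede all other rules has size $2^{\Omega(n^{1/3})}$.

*Proof.* Write $\Phi_n=\bar A_n\vee B_n$, where $A_n=\bigwedge_i\bigvee_\gamma p_{i,\gamma}$. The upper bound follows from Proposition 4.3 and Theorem 3.7. For the lower bound, let $A'$ be the line reached after the co-contractions. Dualising that phase derives $\bar A_n$ from $\overline{A'}$ by contractions. Starting from the general identity $\overline{A'}\vee A'$, we thus obtain a proof of $\Phi_n$ in $\mathsf{KS}\cup\{\mathsf{aw}{\uparrow}\}$ that is only polynomially larger than the given derivation. ∎

**Corollary 4.17.** KS and bounded-depth Frege systems are incomparable with respect to polynomial simulation.

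*Proof.* One direction is due to Das [11]. For the other we use a theorem of Filmus, Pitassi and Santhanam [14]: for every $\eta>0$, bounded-depth tautologies with Frege proofs of size $n^{O(1)}$ have Frege proofs of bounded depth and size $2^{O(n^\eta)}$. Apply it to $\Phi_n$ with $\eta=1/4$. ∎

## 5 Conclusions

The eight local systems between KS and SKS prove the same theorems, and they fall into exactly two classes under polynomial simulation. The six that contain cut or co-contraction are equivalent to Frege systems. The other two are equivalent to each other and are exponentially weaker. In particular, a system for classical logic can be local, cut-free and as efficient as a Frege system at the same time.

We have not determined the exact size of the gap. Since KS polynomially simulates truth tables [11], the tautologies $\Phi_n$ have proofs in KS of size $2^{O(n)}$, and we do not claim that the exponent $1/3$ is optimal. It arises from balancing the range $\exp(\Theta(T))$ of the generators against the range $\exp(\Theta(n/T^2))$ of $W$.

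**Problem 5.1.** Are there tautologies in $n$ variables that have polynomial-size proofs in SKS and need size $2^{\Omega(n)}$ in KS?

It also remains open whether KS polynomially simulates unrestricted dag-like resolution. Several restricted forms of resolution are simulated in [11].

## References

[1] W. N. Anderson and R. J. Duffin. Series and parallel addition of matrices. *J. Math. Anal. Appl.* 26, 1969.

[2] A. Atserias, N. Galesi and P. Pudlák. Monotone simulations of non-monotone proofs. *J. Comput. System Sci.* 65, 2002.

[3] S. J. Berkowitz. On some relationships between monotone and non-monotone circuit complexity. Technical report, University of Toronto, 1982.

[4] K. Brünnler. Locality for classical logic. arXiv preprint, 2003. Published in *Notre Dame J. Formal Logic* 47, 2006.

[5] K. Brünnler and A. F. Tiu. A local system for classical logic. *LPAR*, 2001.

[6] P. Bruscoli and A. Guglielmi. On the proof complexity of deep inference. *ACM Trans. Comput. Logic* 10, 2009. arXiv:0709.1201.

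[7] P. Bruscoli, A. Guglielmi, T. Gundersen and M. Parigot. Quasipolynomial normalisation in deep inference via atomic flows and threshold formulae. *Log. Methods Comput. Sci.* 12, 2016. arXiv:0903.5392.

[8] S. Buss, V. Kabanets, A. Kolokolova and M. Koucký. Expander construction in VNC¹. *ITCS*, 2017.

[9] M. Coudron and T. Vidick. Interactive proofs with approximately commuting provers. *ICALP*, 2015.

[10] A. Das. On the pigeonhole and related principles in deep inference and monotone systems. *CSL-LICS*, 2014.

[11] A. Das. On the relative proof complexity of deep inference via atomic flows. *Log. Methods Comput. Sci.* 11, 2015. arXiv:1502.05860.

[12] I. Dinur, Y. Filmus, P. Harsha and M. Tulsiani. Explicit SoS lower bounds from high-dimensional expanders. *ITCS*, 2021.

[13] S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every dimension. *STOC*, 2016. arXiv:1510.00839.

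[14] Y. Filmus, T. Pitassi and R. Santhanam. Exponential lower bounds for AC⁰-Frege imply superpolynomial Frege lower bounds. *ACM Trans. Comput. Theory* 7, 2015.

[15] M. J. Fischer. The complexity of negation-limited networks: a brief survey. In *Automata Theory and Formal Languages*, LNCS 33, 1975.

[16] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *Theoret. Comput. Sci.* 259, 2001.

[17] A. Guglielmi and T. Gundersen. Normalisation control in deep inference via atomic flows. *Log. Methods Comput. Sci.* 4, 2008. arXiv:0709.1205.

[18] E. Jeřábek. Proof complexity of the cut-free calculus of structures. *J. Logic Comput.* 19, 2009.

[19] E. Jeřábek. A sorting network in bounded arithmetic. *Ann. Pure Appl. Logic* 162, 2011.

[20] T. Kaufman, D. Kazhdan and A. Lubotzky. Isoperimetric inequalities for Ramanujan complexes and topological expanders. *Geom. Funct. Anal.* 26, 2016.

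[21] T. Leighton. Tight bounds on the complexity of parallel sorting. *IEEE Trans. Comput.* 34, 1985.

[22] L. Straßburger. Extension without cut. *Ann. Pure Appl. Logic* 163, 2012.

[23] A. Urquhart. Hard examples for resolution. *J. ACM* 34, 1987.
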